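\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theos}{Theorem}[section]
\newtheorem{coros}{Corollary}[section]
\newtheorem{lemms}{Lemma}[section]
\newtheorem{props}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defis}{Definition}[section]
\newtheorem{rems}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ii}{\mathrm i}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Stokes data and Darboux integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\def\abstractname{R\'esum\'e}
\begin{abstract}
Les donn\'ees de Stokes d'un syst\`eme non lin\'eaire \`a singularit\'e irr\'eguli\`ere non r\'esonante d\'eterminent sa classe analytique d\`es que sa partie lin\'eaire n'a pas d'int\'egrale de Darboux \`a exposants positifs. Aucune condition de petits diviseurs n'est requise. Pour presque toute forme normale de rang $k$ \`a $n$ inconnues, ces donn\'ees classifient toute la classe formelle si et seulement si $n\leq 2k+3$ ou si la forme normale n'a pas de telle int\'egrale. \`A partir de la dimension $7$, il existe un ouvert de classes formelles de champs de vecteurs $1$-r\'esonants qui n'admettent aucun syst\`eme complet d'invariants bor\'eliens.
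\end{abstract}
\def\abstractname{Abstract}
\begin{abstract}
The Stokes data of a non-linear system with a non-resonant irregular singularity determine its analytic class as soon as its linear part has no Darboux integral with positive exponents. This needs no small divisors condition and no sectorial normalization. For almost every normal form of rank $k$ in $n$ unknowns, Stokes data classify the whole formal class if and only if $n\leq 2k+3$ or the normal form has no such integral. From dimension $7$ on, there is an open set of formal classes of $1$-resonant vector fields which have no complete system of Borel invariants, even modulo a Polish group, however diophantine the eigenvalues may be.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider germs of holomorphic vector fields at the origin of $\C^N$ with a diagonal linear part $s=\sum\lambda_ix_i\partial/\partial x_i$. Two germs are \emph{conjugate} if a change of coordinates carries one to the other, and \emph{equivalent} if this holds up to multiplication by a unit. Suppose that the resonances of $s$ are generated by a single monomial $x^r$ which is not a first integral of the normal form. The formal class then depends on finitely many parameters, by a theorem of Ichikawa \cite{Ich}, but the normalizing series usually diverges. The problem is to tell apart the analytic classes inside a formal class. The basic case is that of a system with an irregular singularity,
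\begin{equation}\label{E}
z^{k+1}\frac{dy}{dz}=B(z)y+f(z,y),\qquad y\in\C^n,\quad f=O(|y|^2),
\end{equation}
where $B$ and $f$ are holomorphic at the origin. Here the resonance monomial is $z$.

In dimension two the problem was solved by Martinet and Ramis \cite{MR1,MR2}. The normalizing series is summable, and the Stokes transformations which compare its sums are complete invariants. Stolovitch \cite{Sto} extended this classification to higher dimension, where small divisors appear. He assumed that the eigenvalues lie in a closed half-plane and that the residues satisfy a positivity condition. Braaksma and Stolovitch \cite{BS} bounded the Gevrey order of his sectorial normalizations in terms of the diophantine type. The later classifications of Bittmann \cite{Bit}, for doubly resonant saddle-nodes, and of Chatal and Stolovitch \cite{CS}, for $1$-resonant biholomorphisms, also rest on sectorial normalization under a positivity condition.

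Without such hypotheses, each coefficient of the normalizing series of (\ref{E}) can still be summed. Nothing ensures that the resulting series in $y$ converges, so the Stokes transformations are only formal series in $y$. \'Ecalle's holomorphic invariants \cite{Ec3,Ec92} are defined in this generality. In his theory, invariants of another kind are attached to quasi-resonance (Liouville eigenvalues) and to nihilence (formal first integrals). This suggests that the Stokes data should classify when the eigenvalues are diophantine.

We show that the governing condition is a different one. It is the existence of a {\bf first integral $z^{P_0}\prod\ell_i^{P_i}$ with real exponents $P_i\geq0$} for the linear part of (\ref{E}), where the $\ell_i(z,y)$ are linear in $y$.
\begin{itemize}
\item If there is no such integral, the Stokes data determine the analytic class, {\bf whatever the small divisors} (theorem \ref{complete}). This covers every non-resonant system with an irreducible linear part.
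\item If a $1$-resonant normal form has enough such integrals, its formal class {\bf admits no classification} by Borel invariants, even for diophantine eigenvalues (theorem \ref{wild}). This holds for every resonance monomial.
\item For almost every formal class of systems, we obtain a {\bf necessary and sufficient condition} for the Stokes data to classify (theorem \ref{dicho}).
\end{itemize}
The first result comes from a convergence theorem which holds for an arbitrary matrix $B(z)$: a divergent conjugacy produces a plurisubharmonic first integral of the linear part (theorem \ref{conv}). This is a formal principle, in the spirit of \cite{Hir}. Pluripotential theory was applied to small divisors by P\'erez-Marco \cite{PM}, who used it in a space of parameters; here it is used in the phase space. Our analysis of the first integral follows the principle, familiar from the work of Morales-Ruiz and Ramis \cite{MoR}, that first integrals are invariants of the Galois group.

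\section{Normal forms of $1$-resonant vector fields and systems}

We write $(P,\lambda)=\sum P_i\lambda_i$. We denote by $e_i$ the standard basis vectors and by $|y|$ the maximum norm. For a multiindex $Q$, the symbol $|Q|$ denotes the sum of its entries.

\begin{defis}
The field $s$ is \emph{$1$-resonant}, with resonance monomial $u=x^r$, $r\in\N^N\setminus\{0\}$, if $(r,\lambda)=0$ and if every nonzero $Q\in\N^N$ with $(Q,\lambda)=\lambda_i$ belongs to $e_i+\N r$.
\end{defis}
The $\lambda_i$ are then distinct, and every $Q\in\N^N$ with $(Q,\lambda)=0$ belongs to $\N r$. Under Ichikawa's condition, the vector field is formally equivalent to a normal form
\begin{equation}\label{nf}
X_d=\sum_i d_i(u)\,x_i\frac{\partial}{\partial x_i},\qquad d(u)=\lambda+\cdots+\alpha u^k,\qquad (r,d(u))=u^k,
\end{equation}
where $k\geq1$ and the $d_i$ are polynomials of degree at most $k$ (see \cite{Ich,Sto,BS}). Thus $X_du=u^{k+1}$.

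\begin{defis}
The \emph{cone of positive integrals} of $X_d$ is
$$K(d)=\{P\in[0,\infty)^N\mid (P,d(u))\equiv0\}.$$
\end{defis}
Its elements are the nonnegative real exponents for which $x^P$ is a multivalued first integral. Note that $r\notin K(d)$.

\begin{rems}\label{old}
In \cite{Sto,BS}, sectorial normalization is obtained for $d=\lambda+\alpha u^k$ under the following assumptions, among others. All $\lambda_i$ have nonnegative imaginary part. Moreover, for some $\lambda_{i_0}\in\R^*$, one has $\re(\alpha_i-\lambda_i\alpha_{i_0}/\lambda_{i_0})>0$ for the other real $\lambda_i$. These assumptions force $K(d)=\{0\}$. Indeed, by the first one, $P\in K(d)$ is supported by the real eigenvalues. By the second one it is a multiple of $e_{i_0}$, hence zero.
\end{rems}

We identify (\ref{E}) with the vector field $z^{k+1}\partial_z+(By+f)\partial_y$. Its \emph{linear part} is the system
\begin{equation}\label{L}
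z^{k+1}\frac{dy}{dz}=B(z)y .
\end{equation}

\begin{defis}
Consider two systems (\ref{E}), with right hand sides $F_1$ and $F_2$. A \emph{transversely formal conjugacy} from the first to the second is a series $\Phi=\sum_{m\geq1}\phi_m(z,y)$ such that
\begin{equation}\label{conj}
z^{k+1}\partial_z\Phi+\partial_y\Phi\cdot F_1=F_2(z,\Phi).
\end{equation}
Here $\phi_m$ is a homogeneous polynomial of degree $m$ in $y$ with coefficients in $\C\{z\}^n$, and $\phi_1(0,\cdot)$ is invertible. If the series converges near the origin, it is an \emph{analytic conjugacy}.
\end{defis}

We call (\ref{E}) \emph{non-resonant} if $k\geq1$ and $B(0)=\diag(\lambda_1,\ldots,\lambda_n)$, with the $\lambda_i$ linearly independent over $\Z$. There are then unique polynomials $d_i=\lambda_i+\cdots+\alpha_iz^k$ and a unique series
$$\hat H(z,y)=\hat F(z)y+\sum_{|Q|\geq2}\hat H_Q(z)y^Q,\qquad \hat F(0)=I,$$
with coefficients in $\C[[z]]$, which transforms $z^{k+1}y_i'=d_i(z)y_i$, $1\leq i\leq n$, into (\ref{E}). This normal form is the field (\ref{nf}) with $N=n+1$, $x=(x_0,\ldots,x_n)=(z,y)$, $r=e_0$ and $d_0=z^k$. We denote by $\mathcal E_d$ the set of systems with this normal form. We write $\ell_1,\ldots,\ell_n$ for the components of $\hat F(z)^{-1}y$.

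\begin{defis}
The linear part of a system of $\mathcal E_d$ has a \emph{positive Darboux integral} if there is a nonzero $P\in K(d)$ such that $\ell_i$ converges for every $i\geq1$ with $P_i>0$. The integral is then $z^{P_0}\prod\ell_i^{P_i}$.
\end{defis}
At least two of $P_1,\ldots,P_n$ are then positive, because $\sum_{i\geq1} P_i\lambda_i=0$. Hence a linear part which is irreducible over the field of convergent Laurent series has no such integral.

\section{Summability and Stokes data}

We use three classical facts about linear systems; see \cite{BBRS}, \cite{Sib} and \cite[chapters 7--9]{PS}.

\medskip\noindent$(F_1)$ \emph{Multisummation.} Any system (\ref{L}) has a formal fundamental solution $\hat F(z)z^Le^{q(z)}$. Here $\hat F$ is an invertible matrix of formal Laurent series in a root of $z$,
$$q=\diag(q_1,\ldots,q_n)=\sum_\kappa\Lambda_\kappa z^{-\kappa}$$
is a finite sum over positive rationals $\kappa$, and the constant matrix $L$ commutes with $q$. A direction $\sigma\in\R$ is \emph{singular for} $(i,l)$ if $q_i\neq q_l$ and the leading term of $q_i-q_l$ is real and negative on $\arg z=\sigma$. The singular directions form a discrete set.

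For every other direction $\theta$ there is a fundamental solution $Y_\theta=F_\theta z^Le^q$, with $F_\theta$ asymptotic to $\hat F$ near the ray $\arg z=\theta$. We continue it to the universal cover of a punctured disc. It is locally constant in $\theta$, and across a singular direction we have
$$Y_{\sigma-}=Y_{\sigma+}S_\sigma .$$
The \emph{Stokes matrix} $S_\sigma$ is unipotent. The $(i,l)$ entries of $S_\sigma-I$ and of $\log S_\sigma$ vanish unless $\sigma$ is singular for $(i,l)$.

\medskip\noindent$(F_2)$ \emph{Ramis' density theorem.} The Galois group of (\ref{L}) over the convergent Laurent series is generated, as an algebraic group, by the $S_\sigma$, the exponential torus $\mathcal T$ and the formal monodromy. The torus consists of the matrices $\diag(\psi(q_i))$, where $\psi$ is a character of $\sum\Z q_i$. The formal monodromy normalizes $\mathcal T$ and permutes the $S_\sigma$, $\sigma\in\R$, by conjugation.

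\medskip\noindent$(F_3)$ \emph{The Birkhoff--Malgrange--Sibuya theorem.} Let $D(z)$ be a diagonal $2\times2$ polynomial matrix of degree at most $k$ such that $D(0)$ has distinct eigenvalues. Any $2k$ unipotent matrices, alternately upper and lower triangular, are the Stokes matrices of a system (\ref{L}) obtained from $z^{k+1}y'=Dy$ by a formal transformation $\hat F=I+O(z)$. Its monodromy is conjugate to the product of the diagonal formal monodromy and of these matrices (or of their inverses, according to the conventions).

\medskip
In the non-resonant case, $\hat F$ is the matrix of section 2, $L=\diag(\alpha_i)$ and $z^{k+1}(q_i+\alpha_i\log z)'=d_i$. A summable series converges exactly when its sums in the various directions continue one another. Since $Y_{\sigma+}^{-1}=S_\sigma Y_{\sigma-}^{-1}$,
\begin{equation}\label{row}
\ell_i\text{ converges}\iff\text{the $i$th row of $S_\sigma-I$ vanishes for every }\sigma.
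\end{equation}
So the existence of a positive Darboux integral can be read off from $d$ and the linear Stokes matrices.

Modulo terms of degree $>m$, the monomials $y^Q$, $1\leq|Q|\leq m$, satisfy a linear system whose leading eigenvalues $(Q,\lambda)$ are distinct. Hence each coefficient of $\hat H$ is $k$-summable outside finitely many directions modulo $2\pi$. For $\theta$ outside a countable set, let $H^\theta$ be the formal series in $y$ obtained by summing every coefficient in the direction $\theta$.

\begin{defis}
The \emph{Stokes data} of a non-resonant system are the series $(H^{\theta})^{-1}\circ H^{\theta'}$, $|\theta-\theta'|<\pi/k$, where composition is taken in $y$. They \emph{classify} $\mathcal E_d$ if any two systems of $\mathcal E_d$ with the same Stokes data are analytically conjugate.
\end{defis}
By the uniqueness of $\hat H$, analytically conjugate systems of $\mathcal E_d$ have the same Stokes data up to conjugation by a constant diagonal matrix.

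\begin{lemms}\label{stokes}
Two systems of $\mathcal E_d$ have the same Stokes data if and only if $\hat H_2\circ\hat H_1^{-1}$ is a transversely formal conjugacy.
\end{lemms}
\begin{proof}
Summation respects products. So the sums of the coefficients of $\hat H_2\circ\hat H_1^{-1}$ are the coefficients of $H_2^\theta\circ(H_1^\theta)^{-1}$. The Stokes data coincide exactly when these sums continue one another, that is, when each coefficient converges.
\end{proof}

\section{Main results}

We begin with the convergence theorem. It makes no assumption on the eigenvalues, the resonances or the levels of $B$.

\begin{defis}
A \emph{plurisubharmonic first integral} of (\ref{L}) is a plurisubharmonic function $\varphi\not\equiv-\infty$ on $\Delta\times\C^n$, where $\Delta$ is a disc centered at $0$, such that
$$\varphi(z,ty)=\varphi(z,y)+\log|t|\qquad(t\in\C^*)$$
and such that $\varphi(z,y(z))$ is constant for every local solution of (\ref{L}) over $\Delta\setminus\{0\}$.
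\end{defis}
The logarithm of the modulus of a positive Darboux integral, normalized by $P_1+\cdots+P_n=1$, is an example.

\begin{theos}[Convergence]\label{conv}
If the linear part of (\ref{E}) has no plurisubharmonic first integral, then every transversely formal conjugacy from (\ref{E}) to another such system converges.
\end{theos}

\begin{theos}[Classification without arithmetic]\label{complete}\mbox{}
\begin{enumerate}
\item[(a)] Consider a non-resonant system of $\mathcal E_d$ whose linear part has no positive Darboux integral. Then every system of $\mathcal E_d$ with the same Stokes data is analytically conjugate to it. In particular this holds if the linear part is irreducible, and it holds throughout $\mathcal E_d$ if $K(d)=\{0\}$.
\item[(b)] Let $B$ be arbitrary and $n\geq2$. If the local Galois group of (\ref{L}) contains $SL_n(\C)$ or, for $n$ even, $Sp_n(\C)$, then every transversely formal conjugacy from (\ref{E}) to another such system converges.
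\end{enumerate}
\end{theos}

\begin{rems}
In (a), the eigenvalues may surround the origin, and the divisors $(Q,\lambda)-\lambda_i$ may tend to zero arbitrarily fast. The conjugacy nevertheless converges, even on the fibre $z=0$, where the vector field need not be analytically linearizable.
\end{rems}

The hypothesis in (a) cannot be replaced by a diophantine condition on the eigenvalues.

\begin{ex}
The system
$$z^2y_1'=(1-z)y_1,\qquad z^2y_2'=-(\sqrt2+z)y_2,\qquad z^2y_3'=\ii y_3+\frac{y_1y_2}{(1-y_1)(1-y_2)}$$
is non-resonant, with diophantine eigenvalues. It has the integral $(zy_1)^{\sqrt2}(zy_2)$. Put $\omega=a-b\sqrt2-\ii$. A telescoping sum shows that $\hat H=(y_1,y_2,y_3+g)$, where
$$g=\sum_{a,b\geq1}\frac{(a+b)!}{\omega^{a+b+1}}\,y_1^ay_2^b\sum_{m=0}^{a+b}\frac{\omega^m}{m!}z^{a+b-m}.$$
The coefficients are polynomials in $z$, so the Stokes data are trivial. Yet $g$ diverges: take $m=0$ and a sequence of pairs $(a,b)$ along which $\omega$ is bounded.
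\end{ex}

The residues in this example are very special. Our next result shows that in higher dimension no choice of parameters avoids the phenomenon, and that adding further invariants does not help.

\begin{theos}[Non-classification]\label{wild}
Let $X_d$ be any $1$-resonant normal form (\ref{nf}). Suppose that $K(d)$ has dimension at least $3$ and contains a vector with all components positive. Then there is a continuous map $\xi\mapsto X_\xi$, from the compact space of sequences $\xi=(\xi_l)_{l\geq1}$ in $[1,2]$ to the bounded holomorphic vector fields on a polydisc, with the following properties. Each $X_\xi$ is formally conjugate to $X_d$, and the following are equivalent:
\begin{enumerate}
\item[(i)] $\xi_l=\xi'_l$ for all large $l$;
\item[(ii)] the germs $X_\xi$ and $X_{\xi'}$ are analytically conjugate;
\item[(iii)] the germs $X_\xi$ and $X_{\xi'}$ are analytically equivalent.
\end{enumerate}
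If $X_d$ is the normal form of a non-resonant system, then the $X_\xi$ are systems of $\mathcal E_d$, all with the same Stokes data.
\end{theos}

For the normal forms $d=\lambda+\alpha u^k$ of \cite{Sto,BS}, the hypothesis holds as soon as $N\geq7$ and $0$ is interior to the convex hull of the points $(\lambda_i,\alpha_i)\in\C^2$. In that case $\dim K(d)=N-4$. This condition is open, so it is compatible with any arithmetic condition of full measure. It can be met for every resonance monomial: take a positive vector $P\notin\R r$, and $(\lambda,\alpha)$ generic subject to $(r,\lambda)=(P,\lambda)=(P,\alpha)=0$ and $(r,\alpha)=1$.

Relation (i) is known as $E_1$. Kechris and Louveau \cite[theorem 4.2]{KL} proved that $E_1$ is not the inverse image, under a Borel map, of the orbit relation of a Borel action of a Polish group. We obtain at once:

\begin{coros}
In the formal class of theorem \ref{wild}, there is no Borel map $I$, with values in a Polish space carrying a Borel action of a Polish group, such that $X$ and $X'$ are analytically conjugate exactly when $I(X)$ and $I(X')$ lie in the same orbit. The same holds for analytic equivalence.
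\end{coros}
This excludes every classification in the manner of Martinet and Ramis, by a countable family of power series modulo a group of rescalings.

Finally, we determine the generic formal classes of systems which are classified by Stokes data. Put $\mu_i=e^{2\pi\ii\alpha_i}$. The following conditions hold for Lebesgue almost every $(d_1,\ldots,d_n)\in\C^{n(k+1)}$.
\begin{itemize}
\item $(G_1)$ The $\lambda_i$ are linearly independent over $\Z$.
\item $(G_2)$ The $\mu_i$ are distinct, and for some $c,\gamma>0$ we have $|\mu^Q-\mu_i|\geq c|Q|^{-\gamma}$ for all $i$ and all $Q\in\N^n$ with $|Q|\geq2$.
\item $(G_3)$ Any $2k+2$ or fewer of the polynomials $d_0=z^k,d_1,\ldots,d_n$ are linearly independent over $\R$.
\end{itemize}

\begin{theos}\label{dicho}
Assume $(G_1)$, $(G_2)$ and $(G_3)$. The Stokes data classify $\mathcal E_d$ if and only if
$$K(d)=\{0\}\qquad\text{or}\qquad n\leq2k+3 .$$
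In all other cases, the conclusion of theorem \ref{wild} holds.
\end{theos}

\begin{rems}
Our positive results concern the systems (\ref{E}), which have an analytic center manifold $y=0$. For other resonance monomials we prove only theorem \ref{wild}; by remark \ref{old}, Stolovitch's classification lies in the region $K(d)=\{0\}$. We do not describe which Stokes data occur.
\end{rems}

Theorem \ref{conv} is used in the next section, but its proof is independent of the rest and is given last.

\section{Proof of theorem \ref{complete}}

Suppose that (\ref{L}) has a plurisubharmonic first integral $\varphi$. We shall find a positive Darboux integral in case (a) and a contradiction in case (b). The theorem then follows from theorem \ref{conv} and lemma \ref{stokes}.

\subsection{Invariance under the Stokes matrices}

Here $B$ is arbitrary. For a non-singular direction $\theta$, put
$$\varphi_\theta(c)=\varphi(z,Y_\theta(z)c),\qquad \chi_\theta(\xi)=\max\{\varphi_\theta(c)\mid |c_i|\leq e^{\xi_i}\}\qquad(c\in\C^n,\ \xi\in\R^n).$$
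The function $\varphi_\theta$ is independent of $z$, plurisubharmonic and not identically $-\infty$. We have $\varphi_{\sigma-}=\varphi_{\sigma+}\circ S_\sigma$. The function $\chi_\theta$ is finite, convex and nondecreasing in each variable, and $\chi_\theta(\xi+(t,\ldots,t))=\chi_\theta(\xi)+t$. So its subgradients are nonnegative vectors whose entries have sum $1$. We identify diagonal matrices with vectors.

Let $\mathfrak g_\theta$ be the set of matrices $M$ such that $\varphi_\theta\circ e^{tM}=\varphi_\theta$ for all $t\in\C$. Two plurisubharmonic functions which agree almost everywhere are equal. Hence $M\in\mathfrak g_\theta$ if and only if the holomorphic vector field $(Mc)\partial_c$ annihilates the real distribution $\varphi_\theta$. It follows that $\mathfrak g_\theta$ is a complex Lie algebra.

The \emph{weight components} of a matrix are obtained by grouping its $(i,l)$ entries according to the value of $q_i-q_l$.

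\begin{props}\label{inv}
The function $\varphi_\theta$ does not depend on $\theta$. Its Lie algebra contains every $\Lambda_\kappa$ and every weight component of every $\log S_\sigma$.
\end{props}
\begin{proof}
Let $\kappa\geq0$, and assume that
\begin{equation}\label{ind}
\Lambda_{\kappa'}\in\mathfrak g_\theta\quad\text{for all $\kappa'>\kappa$ and all non-singular $\theta$.}
\end{equation}
This is vacuous when $\kappa$ is the largest exponent of $q$.

\emph{Step 1: removing the higher levels.} Let $S'_\sigma$ be obtained from $S_\sigma$ by deleting the entries for which $q_i-q_l$ has degree $>\kappa$ in $1/z$. Put $T(z)=\sum_{\kappa'>\kappa}\Lambda_{\kappa'}z^{-\kappa'}$. By (\ref{ind}),
$$\varphi_{\sigma-}=\varphi_{\sigma+}\circ\big(e^{T(z)}S_\sigma e^{-T(z)}\big).$$
As $z\to0$ with $\arg z=\sigma$, the matrix in brackets tends to $S'_\sigma$, which is therefore unipotent. Passing to the limit in the sense of distributions, we get
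\begin{equation}\label{red}
\varphi_{\sigma-}=\varphi_{\sigma+}\circ S'_\sigma .
\end{equation}

\emph{Step 2: a bound on a large sector.} Suppose now that $\kappa>0$ is an exponent of $q$. By upper semicontinuity and homogeneity, $\varphi(z,y)\leq\log|y|+C$ for small $z$. So on each non-singular ray $\arg z=\theta'$ we have, for small $z$ and all $c$,
\begin{equation}\label{ray}
\varphi_{\theta'}(c)\leq\log|e^{q(z)}c|+C\log(1/|z|).
\end{equation}
Here and below the constants may depend on the ray.

Fix a non-singular $\theta$, and $\epsilon>0$ such that $[\theta-\epsilon,\theta+\epsilon]$ contains no singular direction. Let $\theta'$ be non-singular with $|\theta'-\theta|<\pi/(2\kappa)+\epsilon$. Every singular $\sigma$ between $\theta$ and $\theta'$ satisfies $|\sigma-\theta'|<\pi/(2\kappa)$. As $S'_\sigma$ involves only degrees $\leq\kappa$, the matrix $e^{q}S'_\sigma e^{-q}$ tends to $I$ on the ray $\theta'$. By (\ref{red}), $\varphi_\theta=\varphi_{\theta'}\circ\Pi$, where $\Pi$ is a product of these $S'_\sigma$ or of their inverses. Thus $e^q\Pi e^{-q}$ is bounded on the ray $\theta'$, and (\ref{ray}) holds there with $\varphi_\theta$ in place of $\varphi_{\theta'}$. In other words,
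\begin{equation}\label{chi}
\chi_\theta(-\re q(z))\leq C\log(1/|z|)\qquad(\arg z=\theta',\ z\to0).
\end{equation}

\emph{Step 3: Liouville's theorem.} Let $P$ be a subgradient of $\chi_\theta$ at any point. By (\ref{ind}), $\chi_\theta$ is invariant under the translations by $\re(t\Lambda_{\kappa'})$, $t\in\C$, $\kappa'>\kappa$. Hence $(P,\Lambda_{\kappa'})=0$ for $\kappa'>\kappa$. By (\ref{chi}), $\re(P,q(z))\geq-C\log(1/|z|)$ on each ray $\theta'$ of step 2. So $(P,\Lambda_\kappa)z^{-\kappa}$ has nonnegative real part on these rays. They are dense in a sector of opening $>\pi/\kappa$, and therefore $(P,\Lambda_\kappa)=0$.

Since this holds for all subgradients, $\chi_\theta$ is invariant under the translations by $\re(t\Lambda_\kappa)$. For each $c$, the subharmonic function $t\mapsto\varphi_\theta(e^{t\Lambda_\kappa}c)$ is then bounded above on $\C$. It is therefore constant, possibly equal to $-\infty$. Thus $\Lambda_\kappa\in\mathfrak g_\theta$.

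\emph{Step 4: conclusion.} By descending induction on the exponents, (\ref{ind}) holds with $\kappa=0$. In that case $S'_\sigma=I$, so (\ref{red}) shows that all the $\varphi_\theta$ are equal to one function $\varphi_*$. Let $\mathfrak g$ be its Lie algebra. We have $\varphi_*\circ S_\sigma=\varphi_*$. Hence $\mathfrak g$ is stable under the unipotent map $\operatorname{Ad}S_\sigma$, and so under its logarithm $\operatorname{ad}\log S_\sigma$. In particular $[\Lambda_\kappa,\log S_\sigma]\in\mathfrak g$ for every $\kappa$.

Being stable under the commuting semisimple maps $\operatorname{ad}\Lambda_\kappa$, the algebra $\mathfrak g$ contains the weight components of its elements. Each component of $\log S_\sigma$ has a nonzero weight. It is thus a multiple of a component of some $[\Lambda_\kappa,\log S_\sigma]$, and it belongs to $\mathfrak g$.
\end{proof}

\subsection{The non-resonant case}

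Let $J$ be the set of indices $i$ for which $\ell_i$ converges. The differences $\lambda_i-\lambda_l$, $i\neq l$, are distinct. So the weight components of $\log S_\sigma$ are multiples of elementary matrices $E_{il}$. If $i\notin J$, then by (\ref{row}) some $\log S_\sigma$ has a nonzero $i$th row, and $E_{il}\in\mathfrak g$ for some $l\neq i$. Thus $\varphi_*$ is invariant under $c_i\mapsto c_i+tc_l$. It is independent of $c_i$ where $c_l\neq0$, hence everywhere. Consequently $\varphi_*$ is a function of $(c_i)_{i\in J}$, and
$$\varphi(z,y)=\varphi_*\Big(\big(z^{-\alpha_i}e^{-q_i(z)}\ell_i(z,y)\big)_{i\in J}\Big)$$
on the universal cover of a small punctured disc.

For small $z$, any values of modulus $\leq1$ of the $\ell_i$, $i\in J$, are attained with $|y|\leq2$. Since $\varphi$ is bounded above there, $\chi_\theta(-\re(q(z)+\alpha\log z))\leq C$ on the whole universal cover. Let $P'=(P_1,\ldots,P_n)$ be a subgradient of $\chi_\theta$. It is nonnegative, nonzero and supported by $J$, and $\re(P',q(z)+\alpha\log z)$ is bounded below. This forces $(P',q)=0$. Varying $\arg z$ shows that $(P',\alpha)$ is real, and letting $z\to0$ shows that $P_0:=-(P',\alpha)\geq0$. Hence $(P_0,P')\in K(d)$ gives a positive Darboux integral. This proves (a).

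\subsection{Large Galois groups}

Let $U$ be generated by the unipotent one-parameter groups $t\exp(\C\log S_\sigma)t^{-1}$, for $t\in\mathcal T$ and $\sigma$ singular. Conjugation by $t$ multiplies each weight component by a scalar. So $U$ preserves $\varphi_*$, by proposition \ref{inv}.

The group $U$ is algebraic, because it is generated by connected algebraic subgroups. By $(F_2)$ it is a normal subgroup of the Galois group, with solvable quotient. It therefore contains every perfect subgroup of the Galois group. The groups $SL_n(\C)$ and $Sp_n(\C)$ are perfect and transitive on $\C^n\setminus\{0\}$. Under the hypothesis of (b), $\varphi_*$ would be constant on that set, contrary to $\varphi_*(2c)=\varphi_*(c)+\log2$. \qed

\section{Proof of theorem \ref{wild}}

The idea is to insert a $2\times2$ linear block in $X_d$. Its Stokes matrices let us move an eigenvalue of its monodromy without changing the formal class. We give this eigenvalue a Liouville position with respect to the monomials whose exponents are close to a ray of $K(d)$.

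\subsection{Two fibre variables}

If $r$ has only one nonzero component, then $u$ is a coordinate. We number the coordinates so that $r=e_0$ and call this case (A). Otherwise we number them so that $r_1,r_2>0$ and call this case (B).

\begin{lemms}\label{lattice}
There are $P\in K(d)$, $W_1,W_2\in\N^N$ and $\nu_1,\nu_2\in\Q^N$ with
$$(\nu_a,W_b)=\delta_{ab},\qquad(\nu_a,r)=(\nu_a,P)=0,\qquad(W_1-W_2,\lambda)\neq0 .$$
In case (A), $P_0>0$ and, after renumbering, $W_a=\nu_a=e_a$. In case (B), all $P_i$ are positive and $W_1-W_2=e_1$.
\end{lemms}
\begin{proof}
Let $\mathcal K=\{P\in\R^N\mid(P,d)\equiv0\}$. By hypothesis $\dim\mathcal K\geq3$, and $\mathcal K$ contains a positive vector.

In case (A), the polyhedron $\{P\in K(d)\mid P_0=1\}$ has dimension at least $2$ and contains no line. Let $P$ be a vertex. At least two of its components vanish, say $P_1$ and $P_2$. Also $\lambda_1\neq\lambda_2$.

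In case (B), take $W_1=e_1+e_3$ and $W_2=e_3$. We have $\lambda_1\neq0$ because $e_1\notin\N r$. Consider pairs $(\nu_1,\nu_2)$ of real vectors orthogonal to $r$. Since $r\notin\mathcal K$, they induce arbitrary pairs of linear forms on $\mathcal K$. The pairs which are independent on $\mathcal K$ and have a common positive zero $P\in\mathcal K$ form a nonempty open set. Since $r,W_1,W_2$ are independent, the matrix $((\nu_a,W_b))$ is invertible on a dense open set. Choose a rational pair in both sets, and multiply it by the inverse of that matrix.
\end{proof}

Put
$$w_a=x^{W_a},\qquad w=\begin{pmatrix}w_1\\w_2\end{pmatrix},\qquad\partial_a=w_a^{-1}\sum_i\nu_{a,i}\,x_i\frac{\partial}{\partial x_i}.$$
We call $Q\in\Z^N$, and the monomial $x^Q$, \emph{basic} if $(\nu_1,Q)=(\nu_2,Q)=0$. A series is basic if all its monomials are. Thus $u$ is basic, $\partial_a$ annihilates basic series, and $\partial_aw_b=\delta_{ab}$. In both cases, the fields $uw_b\partial_a$ are holomorphic and vanish to order at least $2$ at the origin.

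Some power of each $x_i$ is the product of a basic monomial and integer powers of $w_1$ and $w_2$. So it suffices to check a conjugacy between vector fields on $w$ and on the basic monomials. For a pair $g=(g^1,g^2)$ of basic series, we write $V(g)=g^1\partial_1+g^2\partial_2$. These fields commute with one another.

\subsection{Approximate solutions}

Fix $\epsilon_0\in(0,1)$ so small that every $Q\in\Z^N$ within distance $\epsilon_0$ of $\R P$ is basic and has $Q_i=0$ whenever $P_i=0$. This is possible because the $\nu_a$ are rational. Set $t_0=0$ and $Q_0=0$. By Dirichlet's theorem, we can choose inductively integers $t_j>t_{j-1}$, as large as we wish, and $Q_j\in\Z^N$ such that $Q_j-Q_{j-1}$ is within distance $\epsilon_02^{-j}e^{-t_{j-1}^2}$ of $(t_j-t_{j-1})P$. The $Q_j$ are basic, and there is $R\in\R^N$ such that
\begin{equation}\label{R}
Q_j=t_jP+R_j,\qquad |R_j-R|\leq e^{-t_j^2}.
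\end{equation}
Since $P\notin\R r$, we may also arrange that the $Q_j$ are pairwise incongruent modulo $\Z r$.

Let $D(u)=\diag((W_1,d(u)),(W_2,d(u)))$. We apply $(F_3)$ to $D-(R,d)I$. Take one upper and one lower Stokes matrix with off-diagonal entries $1$ and $\beta$, and all the others equal to $I$. The determinant of the monodromy does not depend on $\beta$, and its trace is a non-constant affine function of $\beta$. We can thus choose $\beta$ so that $1$ is an eigenvalue.

We obtain a matrix $\mathcal B(u)=D(u)+O(u)$, holomorphic for $|u|<2\rho$ with $\rho\leq1$, which has two properties. First, a formal matrix $\hat F=I+O(u)$ transforms $u^{k+1}w'=Dw$ into $u^{k+1}w'=\mathcal Bw$. Second, the system
\begin{equation}\label{v}
u^{k+1}v'=(\mathcal B-(R,d)I)v
\end{equation}
has a nonzero single-valued solution $v=\sum_{m\in\Z}v^{(m)}u^m$ on $0<|u|<2\rho$. This solution vanishes nowhere.

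Choose $\epsilon>0$ with $P_i>\epsilon r_i$ whenever $P_i>0$; note that $r_i=0$ when $P_i=0$. Put
$$m_j=\lfloor\epsilon t_j\rfloor,\qquad v_j=\sum_{m\geq-m_j}v^{(m)}u^m,\qquad g_j=x^{Q_j}v_j(u),\qquad\mathcal Lg=X_dg-\mathcal Bg .$$
We discard finitely many $j$. Then $x^{Q_j-m_jr}\partial_a$ is a holomorphic vector field, homogeneous of degree at least $\max(2,\epsilon't_j)$ for some $\epsilon'>0$. The functions $u^{m_j}v_j$ are holomorphic and, by the maximum principle, uniformly bounded for $|u|\leq\rho$. Writing $\|\cdot\|_{\rho'}$ for the supremum on $|x|\leq\rho'$, we get
\begin{equation}\label{gj}
\|V(g_j)\|_{\rho'}\leq C(\rho')^{\epsilon't_j}\qquad(0<\rho'\leq\rho).
\end{equation}

\begin{lemms}\label{small}
The fields $V(\mathcal Lg_j)$ are holomorphic, and $\|V(\mathcal Lg_j)\|_\rho^{1/t_j}\to0$.
\end{lemms}
\begin{proof}
Since $(P,d)=0$, we have $X_dx^{Q_j}=(R_j,d)x^{Q_j}$. By (\ref{v}), $\mathcal Lg_j=x^{Q_j}\eta_j(u)$, where
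$$\eta_j=\Big(u^{k+1}\frac{d}{du}-\mathcal B+(R,d)I\Big)(v_j-v)+(R_j-R,d)v_j .$$
The polar part of $v$ is an entire function of $1/u$. So on the circle $|u|=\rho$, the difference $v_j-v$ and its derivative are $O(\delta^{t_j})$ for every $\delta>0$. By (\ref{R}), the same is true of $\eta_j$. Finally $u^{m_j}\eta_j$ is holomorphic for $|u|\leq\rho$, and the maximum principle applies to it.
\end{proof}

\subsection{The family $X_\xi$}

After passing to a subsequence, we have $\|V(\mathcal Lg_j)\|_\rho\leq(2j)^{-t_j}$ and $t_j\geq j$ for all $j\geq1$. Choose integers $1\leq l(j)\leq j$ such that each value $l\geq1$ is taken for infinitely many even $j$ and infinitely many odd $j$. Put
$$c_j(\xi)=\begin{cases}l(j)^{t_j}\,\xi_{l(j)}&\text{for $j$ even},\\ l(j)^{t_j}&\text{for $j$ odd},\end{cases}\qquad\hat g_\xi=\sum_jc_j(\xi)g_j,$$
and
$$X_\xi=X_d+\sum_{a,b}(\mathcal B-D)_{ab}(u)\,w_b\partial_a+\sum_jc_j(\xi)V(\mathcal Lg_j).$$
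The $j$th term of the last sum has norm at most $2^{1-j}$. So $X_\xi$ is bounded and holomorphic on $|x|<\rho$, and it depends continuously on $\xi$. It acts as $X_d$ on basic monomials, and $X_\xi w=\mathcal Bw+\mathcal L\hat g_\xi$.

Let $\Gamma_\xi$ be the formal time-one map of $\sum(\log\hat F)_{ab}(u)w_b\partial_a$, followed by that of $V(\hat g_\xi)$. This formal diffeomorphism preserves the basic monomials, and
\begin{equation}\label{Gamma}
w\circ\Gamma_\xi=\hat F(u)w+\hat g_\xi .
\end{equation}
We have
$$X_d(w\circ\Gamma_\xi)=\mathcal B(\hat Fw+\hat g_\xi)+\mathcal L\hat g_\xi=(X_\xi w)\circ\Gamma_\xi .$$
Hence $\Gamma_\xi$ conjugates $X_d$ to $X_\xi$.

It follows that the time-one map of $V(\hat g_{\xi'}-\hat g_\xi)$ conjugates $X_\xi$ to $X_{\xi'}$. If $\xi_l=\xi'_l$ for $l>l_0$, then $|c_j(\xi')-c_j(\xi)|\leq l_0^{t_j}$, and this vector field converges near the origin by (\ref{gj}). So (i) implies (ii). Clearly (ii) implies (iii).

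In case (A), the degree of $x^{Q_j}$ in $y$ tends to infinity, and we may assume that it is always at least $2$. Then $X_\xi$ is a system (\ref{E}). The map $w\mapsto w+\hat g_{\xi'}-\hat g_\xi$ is a transversely formal conjugacy, tangent to the identity. By lemma \ref{stokes}, this proves the last assertion of the theorem.

\subsection{End of proof of theorem \ref{wild}}

It remains to show that (iii) implies (i). Let $X$ be a vector field, $\Psi$ a map and $h$ a series with $h(0)=0$. We write $\exp(hX)\Psi$ for the map which sends $x$ to the image of $\Psi(x)$ under the flow of $X$ at time $h(x)$.

\begin{lemms}\label{sym}
Let $\hat\Psi$ be a formal diffeomorphism with $D\hat\Psi\cdot X_d=U\,X_d\circ\hat\Psi$, where $U$ is a formal unit. There is $h\in\C[[x]]$, with $h(0)=0$, such that $\Psi=\exp(hX_d)\hat\Psi$ has components $x_i\phi_i(u)$, where the $\phi_i$ are convergent units.
\end{lemms}
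\begin{proof}
Passing from $\hat\Psi$ to $\Psi$ replaces $U$ by $U+X_dh$. The operator $X_d$ is bijective on $x^Q\C[[u]]$ whenever $(Q,\lambda)\neq0$. So we can choose $h$ such that $U+X_dh=p(u)$ is a series in $u$.

Then $\Psi$ conjugates the normal form $X_d/p$ to $X_d$. It therefore conjugates their semisimple parts $s/p(0)$ and $s$. Hence there is a permutation $\pi$ with $p(0)\lambda_i=\lambda_{\pi(i)}$ and $\Psi_i=x_{\pi(i)}\phi_i(u)$, where the $\phi_i$ are formal units. The equation for $\Psi$ becomes
\begin{equation}\label{phi}
d_{\pi(i)}(u)+u^{k+1}\phi_i'/\phi_i=p(u)\,d_i(u\circ\Psi).
\end{equation}
For any $P\in K(d)$, this shows that $\sum P_id_{\pi(i)}$ is divisible by $u^{k+1}$, hence zero. So $\pi$ preserves $K(d)$, and by averaging $K(d)$ contains a nonzero $\pi$-invariant vector. If $p(0)\neq1$, the sum of the $\lambda_i$ over each cycle of $\pi$ vanishes. The indicator vector of each cycle then lies in $\N r$, so the invariant vector is a multiple of $r$. This contradicts $r\notin K(d)$. Thus $p(0)=1$ and $\pi$ is the identity.

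Now $u\circ\Psi=\sigma(u)$ is a series in $u$. Since $X_du^{-k}=-k$, adding $h_1\in u\C[[u]]$ to $h$ preserves the form of $\Psi$ and replaces $\sigma^{-k}$ by $\sigma^{-k}-kh_1$. We may therefore assume that $\sigma^{-k}$ is a polynomial in $1/u$. Then $\sigma$ converges, and so does $p=u^{k+1}\sigma'/\sigma^{k+1}$. By (\ref{phi}), the $\phi_i$ converge too.
\end{proof}

Let $\Phi$ be an analytic equivalence from $X_\xi$ to $X_{\xi'}$. Apply the lemma to $\hat\Psi=\Gamma_{\xi'}^{-1}\circ\Phi\circ\Gamma_\xi$, write again $\sigma(u)=u\circ\Psi$, and put
$$\Phi_1=\Gamma_{\xi'}\circ\Psi\circ\Gamma_\xi^{-1}=\exp(\tilde hX_{\xi'})\Phi,\qquad\tilde h=h\circ\Gamma_\xi^{-1}.$$
Since $u\circ\Phi_1=\sigma(u)$, we have $k\tilde h=(u\circ\Phi)^{-k}-\sigma(u)^{-k}$. A formal power series which is a quotient of convergent ones is convergent. Hence $\tilde h$ and $\Phi_1$ converge.

Put $T(u)=\hat F(\sigma(u))\diag(\phi^{W_1},\phi^{W_2})\hat F(u)^{-1}$. By (\ref{Gamma}),
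$$w\circ\Phi_1=T(u)w+\sum_jx^{Q_j}\Big(c_j(\xi')\phi(u)^{Q_j}v_j(\sigma(u))-c_j(\xi)T(u)v_j(u)\Big).$$
The exponents $W_1,W_2,Q_1,Q_2,\ldots$ are pairwise incongruent modulo $\Z r$. So the terms of this sum have no monomial in common, and in particular $T$ converges.

Evaluate at a point close to the origin, with nonzero coordinates, where the Taylor series of $w\circ\Phi_1$ converges absolutely. Let $u_0\neq0$ be the value of $u$ there, and let $\tau=\phi(u_0)\in(\C^*)^N$. The terms of the sum are bounded. So for some $M$ and all $j$,
$$\big|c_j(\xi')\tau^{Q_j}v_j(\sigma(u_0))-c_j(\xi)T(u_0)v_j(u_0)\big|\leq M^{t_j}.$$
Fix $l>M$, divide by $l^{t_j}$, and let $j\to\infty$ with $l(j)=l$. Recall that $v_j\to v$, that $v$ vanishes nowhere and that $T(u_0)$ is invertible. Put $b=|T(u_0)v(u_0)|/|v(\sigma(u_0))|$, which is positive and finite. We find that $|\tau^{Q_j}|$ tends to $b$ along the odd $j$ and to $b\,\xi_l/\xi'_l$ along the even $j$. But by (\ref{R}), the whole sequence
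$$\log|\tau^{Q_j}|=t_j\sum_iP_i\log|\tau_i|+\sum_iR_{j,i}\log|\tau_i|$$
has a limit in $[-\infty,+\infty]$. Hence $\xi_l=\xi'_l$ for all $l>M$. \qed

\section{Proof of theorem \ref{dicho}}

We need two observations on transversely formal conjugacies, which will also serve in the last section. After a holomorphic linear transformation of the second system, we may assume that $\phi_1=y$. The two systems then have the same linear part. Let $\Delta=\{|z|<2\rho\}$ be a disc over which both are holomorphic for small $y$.

First, by (\ref{conj}), the coefficients of $\phi_m$ solve a linear differential system whose only singular point in $\Delta$ is $0$. Its right hand side is built from $\phi_1,\ldots,\phi_{m-1}$. By induction, every $\phi_m$ is holomorphic on $\Delta\times\C^n$.

Second, let $h_1$ and $h_2$ be the holonomy maps of the two systems along a path in $\Delta\setminus\{0\}$ from $z_0$ to $z$. They are germs of biholomorphisms of $(\C^n,0)$ with the same linear part. Integrating (\ref{conj}) along the path, degree by degree, gives the formal identity
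\begin{equation}\label{hol}
\Phi(z,\cdot)=h_2\circ\Phi(z_0,\cdot)\circ h_1^{-1}.
\end{equation}

The next lemma is the classical path lifting argument (compare \cite{MM}).

\begin{lemms}\label{siegel}
If the eigenvalues of the monodromy of (\ref{L}) satisfy the conditions on $\mu$ in $(G_2)$, then every transversely formal conjugacy from (\ref{E}) converges.
\end{lemms}
\begin{proof}
Take for the path the circle $|z|=\rho$, based at $z_0=\rho$. By Siegel's theorem (see \cite{Arn}), $h_1$ and $h_2$ are analytically linearizable. As there is no resonance, the formal conjugacy between them which is tangent to the identity is unique. So $\Phi(z_0,\cdot)$ converges. By (\ref{hol}) along arcs of the circle, $|\phi_m|\leq C^m$ for $|z|=\rho$ and $|y|\leq1$. The maximum principle extends this bound to $|z|\leq\rho$.
\end{proof}

We now prove the theorem. By $(G_3)$, a nonzero $P\in K(d)$ has at least $2k+3$ nonzero components.

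If $K(d)=\{0\}$, theorem \ref{complete} applies to every system of $\mathcal E_d$.

Suppose that $n\leq2k+3$. By theorem \ref{complete}, we need only consider a system whose linear part has a positive Darboux integral. At least $2k+2\geq n-1$ of the forms $\ell_i$ then converge. Each of these is an eigenform of the monodromy, with eigenvalue $\mu_i$. The determinant of the monodromy is $\prod\mu_i$, because
$$\operatorname{tr}B-\sum_{i=1}^nd_i=z^{k+1}(\log\det\hat F)'.$$
So the eigenvalues of the monodromy are $\mu_1,\ldots,\mu_n$. Lemmas \ref{stokes} and \ref{siegel} conclude this case.

Finally, suppose that $n\geq2k+4$ and $0\neq P\in K(d)$. By $(G_3)$, the $d_i$ with $P_i>0$ span the real vector space of polynomials of degree at most $k$, which has dimension $2k+2$. So there is a real linear relation among $d_0,\ldots,d_n$ whose coefficients outside the support of $P$ are all equal to $1$. Adding a large multiple of $P$ gives a positive vector of $K(d)$. Hence $\dim K(d)=n+1-(2k+2)\geq3$, and theorem \ref{wild} applies. \qed

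\section{Proof of theorem \ref{conv}}

We keep the normalization $\phi_1=y$ and the disc $\Delta=\{|z|<2\rho\}$ of the previous section. Since $\Phi$ is not known to converge anywhere, there is no domain of convergence to work with. We use instead the set of points where the growth of $\Phi$ is controlled by its growth on a fixed polydisc.

\subsection{Controlled sets}

For power series in $\tau$, we write $a\ll b$ if the moduli of the coefficients of $a$ are bounded by the coefficients of $b$. For a relatively compact subset $E$ of $\Delta\times\C^n$, define the formal series
$$A_E(\tau)=\sum_{m\geq1}\tau^m\sup_E|\phi_{m+1}| .$$
Let $E_t=\{|z|\leq\rho,\ |y|\leq t\}$ and $A=A_{E_1}$. We say that $E$ is \emph{controlled} if
$$A_E(\tau)\ll G(\tau,A(\tau))$$
for some convergent series $G(\tau,a)$ with nonnegative coefficients and $G(0,0)=0$. Subsets and finite unions of controlled sets are controlled.

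Let $\Omega\subset\Delta\times\C^n$ be the set of points which have a controlled neighborhood. It is open, it contains the interior of $E_1$, and its compact subsets are controlled. By homogeneity, $(z,y)\in\Omega$ implies $(z,ty)\in\Omega$ for $0<|t|\leq1$.

\begin{lemms}\label{flow}
The set $\Omega$ is invariant under the continuation of solutions of (\ref{L}) along paths in $\Delta\setminus\{0\}$. In particular, it contains $\Delta\times\{0\}$.
\end{lemms}
\begin{proof}
Let $(z_0,y_0)\in\Omega$ with $z_0\neq0$, and take a path from $z_0$ to $z_1$. For $z$ near $z_1$, extend the path by the segment $[z_1,z]$. Let $h_{1,z}$ and $h_{2,z}$ be the holonomy maps, and $M_z$ their common linear part. These maps and their inverses are holomorphic in $(z,y)$ near $(z_1,0)$.

Choose $\delta>0$ such that $E=\{z_0\}\times\{|y-y_0|\leq2\delta\}$ is controlled. Let $\mathcal U$ be a small neighborhood of $(z_1,M_{z_1}y_0)$ on which $w=M_z^{-1}y$ satisfies $|w-y_0|\leq\delta$. The estimates below are uniform for $(z,y)\in\mathcal U$. We evaluate the three factors of (\ref{hol}) in turn, starting from the point $\tau y$.

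First,
$$\tau^{-1}h_{1,z}^{-1}(\tau y)=w+\varepsilon(\tau),\qquad\varepsilon\ll e(\tau):=\frac{C\tau}{1-C\tau}.$$
Cauchy's inequalities on the polydisc of center $w$ and radius $\delta$ give
$$\phi_m(z_0,w+\varepsilon(\tau))\ll(1-e(\tau)/\delta)^{-n}\sup_E|\phi_m| .$$
Therefore $\tau^{-1}\Phi(z_0,\tau(w+\varepsilon))=w+\eta(\tau)$, where
$$\eta\ll b(\tau):=e(\tau)+(1-e(\tau)/\delta)^{-n}A_E(\tau).$$
Finally, the map $(\tau,\eta)\mapsto\tau^{-1}h_{2,z}(\tau(w+\eta))-y$ is holomorphic and uniformly bounded on a fixed polydisc, and it vanishes at the origin. By (\ref{hol}), substituting $\eta(\tau)$ in it gives $\sum_{m\geq1}\tau^m\phi_{m+1}(z,y)$. Hence
$$A_{\mathcal U}\ll\frac{C'(\tau+b)}{1-C'(\tau+b)}$$
for some $C'$. Since $E$ is controlled, so is $\mathcal U$.
\end{proof}

\begin{lemms}\label{convex}
The set $\Omega$ is pseudoconvex.
\end{lemms}
\begin{proof}
Let $E\subset\Omega$ be compact. Choose a closed ball $\mathbb B\subset\C^{n+1}$, centered at $0$, such that $E'=E+\mathbb B\subset\Omega$. The polynomial hull $\widehat{E'}$ is a compact subset of the convex set $\Delta\times\C^n$. There each $\phi_m$ is a locally uniform limit of polynomials. So $A_{\widehat{E'}}=A_{E'}$, and $\widehat{E'}$ is controlled.

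Hulls commute with translations, so $\widehat E+\mathbb B\subset\widehat{E'}$. Hence $\widehat E\subset\Omega$, and $\Omega$ is holomorphically convex.
\end{proof}

\subsection{End of proof of theorem \ref{conv}}

Define
$$\varphi(z,y)=-\log\sup\{t>0\mid(z,ty)\in\Omega\}.$$
The set $\{(z,y,t)\in\Delta\times\C^n\times\C\mid(z,ty)\in\Omega\}$ is pseudoconvex, by lemma \ref{convex}. It is the complete Hartogs domain $|t|<e^{-\varphi(z,y)}$ over $\Delta\times\C^n$. By Hartogs' theorem (see \cite[section 2.2]{JP}), $\varphi$ is plurisubharmonic or identically $-\infty$. Clearly $\varphi(z,ty)=\varphi(z,y)+\log|t|$. By lemma \ref{flow}, $\varphi$ is constant along the solutions of (\ref{L}). The hypothesis of the theorem therefore gives $\varphi\equiv-\infty$, that is, $\Omega=\Delta\times\C^n$.

In particular $E_2$ is controlled. Since $A_{E_2}(\tau)=2A(2\tau)$, we obtain
\begin{equation}\label{poincare}
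A(2\tau)\ll G(\tau,A(\tau)).
\end{equation}
We conclude as in Poincar\'e's linearization theorem. Write $A=\sum a_m\tau^m$ and $G(\tau,a)=\gamma a+G_1(\tau,a)$, with $\partial_aG_1(0,0)=0$. The coefficient of $\tau^m$ in $G_1(\tau,A)$ is a polynomial in $a_1,\ldots,a_{m-1}$ with nonnegative coefficients. By (\ref{poincare}), it is at least $(2^m-\gamma)a_m$, hence at least $a_m$ for large $m$. Thus
$$A\ll p(\tau)+G_1(\tau,A),$$
where the polynomial $p$ is a truncation of $A$.

By the implicit function theorem, the equation $\tilde A=p(\tau)+G_1(\tau,\tilde A)$ has a convergent solution with $\tilde A(0)=0$. Induction on $m$ gives $A\ll\tilde A$. Hence $\sup_{E_1}|\phi_m|\leq C^m$ for some $C$, and $\Phi$ converges for $|z|<\rho$, $|y|<1/C$. \qed

\end{document}
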